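\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\one}[1]{\mathbf 1_{#1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathsf D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cc}{\mathbf c}
\newcommand{\bX}{\mathbf X}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\title[Nontrapping estimates in trapping geometries]
{Helmholtz and dispersive equations with a rough density:
nontrapping estimates in trapping geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
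\begin{abstract}
We consider the operator
\[
  L=-\rho^{-1}\nabla\cdot(\rho\,a(x)\nabla)
\]
on $\R^n$, $n\ge2$, where $a$ is smooth and equal to $I$ outside a ball,
and $\rho$ is a localized lognormal density with exponential covariance.
The rays of $L$ do not depend on $\rho$ and may be stably trapped.
We prove that nevertheless, almost surely, $L$ satisfies the Morrey--Campanato
resolvent estimate of the free Laplacian, without loss, at all high frequencies.
This holds for every $a$ if the fluctuations of $\rho$ are strong enough.
If $a$ has no self-focal points, it holds for fluctuations of any size which
meet every trapped ray. For smoother Mat\'ern densities the estimate holds
only if no ray is trapped.
Lossless smoothing estimates for $e^{itL}$ and $e^{it\sqrt L}$ follow.
\end{abstract}
\maketitle

\section{Introduction}

Solutions of the Helmholtz equation $\Delta v+(k^2+i\varepsilon)v=f$ on $\R^n$
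satisfy, for $k\ge1$ and $\varepsilon\neq0$, the estimate of Agmon and
H\"ormander \cite{AH}
\begin{equation}\label{eq:main}
  k\|v\|_Y+\|\nabla v\|_Y\le C\|f\|_{Y^*},
  \qquad
  \|v\|_Y^2:=\sup_{R\ge1}\frac1R\int_{|x|\le R}|v|^2dx,
\end{equation}
where $Y^*$ is the predual of $Y$. Through Kato's theory \cite{Ka}, this bound
gives the gain of half a derivative for the Schr\"odinger equation and the
integrated decay of local energy for the wave equation.

Estimate \eqref{eq:main} has been extended to many operators with variable
coefficients, often by the multiplier method of Morawetz. Perthame and Vega
\cite{PV} treated a variable refraction index, and Rodnianski and Tao \cite{RoT}
asymptotically conic manifolds. Cacciafesta, D'Ancona and Luc\`a \cite{CDL},
whose paper is our starting point, allowed all coefficients to vary and gave
explicit conditions on them. Bounds for discontinuous and for random
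coefficients are in \cite{GPS} and \cite{PS}. In each case the lossless bound
rests on a hypothesis which prevents the trapping of rays.

For smooth coefficients such a hypothesis is necessary. One trapped ray rules out
uniform local energy decay \cite{Ra} and the full smoothing effect \cite{Do}, and
it forces a loss of at least $\log k$ in \eqref{eq:main}; see \cite{BBR} and
\cite[Theorem 7.1]{DZ}. The loss is logarithmic for thin hyperbolic trapped sets
\cite{NZ}, while for stable trapping it can be as large as $e^{ck}$ \cite{Bu}.
The exponential growth is known to be fragile. The loss is at most polynomial for
most frequencies \cite{LSW} and, at a given frequency, for most single-signed
perturbations of the wave speed \cite{SWZ}. On manifolds with cone points there is
no loss if only diffracted rays are trapped, under suitable geometric conditions
\cite{BW}. We know of no lossless estimate for a selfadjoint operator with stably
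trapped rays.

In this paper we show that nontrapping ceases to be necessary at a precise level
of regularity. We fix an arbitrary smooth principal symbol and give the medium a
static random density with the regularity of Brownian motion. This leaves all the
rays unchanged and introduces no dissipation. Yet \eqref{eq:main} holds almost
surely for \emph{all} large $k$.

We consider the equation
\begin{equation}\label{eq:helm}
  Lv-(k^2+i\varepsilon)v=f,\qquad
  L=-\rho^{-1}\nabla\cdot(\rho\,a(x)\nabla),\qquad x\in\R^n,\ n\ge2 .
\end{equation}

\textsc{Assumptions on $a(x)$.}
The matrix $a(x)$ is smooth, real, symmetric and positive definite, and $a=I$
outside a ball $B_{r_0}$. We put
\[
  p(x,\xi)=a(x)\xi\cdot\xi-1,\qquad \Sigma=\{p=0\},\qquad X=\tfrac12\{p,\cdot\},
\]
and write $\Sigma_x$ for the fibre of $\Sigma$ over $x$. The \emph{rays} are the
orbits of the flow $\Phi_t$ of $X$ on $\Sigma$, that is, the unit speed geodesics
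of the metric $a^{-1}$. A ray is \emph{trapped} if it is bounded. A point $x$ is
\emph{self-focal} if the $\xi\in\Sigma_x$ whose rays return to $x$ form a set of
positive measure.

\textsc{Assumptions on $\rho(x)$.}
We take $\rho=e^{2\sigma\zeta}$. Here $\sigma\in C_c^\infty(\R^n)$ is real, and
$\zeta$ is the Mat\'ern field of smoothness $\nu$, namely the real centered
Gaussian field with
\[
  \E\,\zeta(x)\zeta(y)=\int e^{iq\cdot(x-y)}\bra q^{-n-2\nu}dq .
\]
For $\nu=1/2$ the covariance is a multiple of $e^{-|x-y|}$, and $\rho$ is H\"older
continuous of every order less than $1/2$. The operator $L$ is selfadjoint on
$L^2(\rho\,dx)$ with form domain $H^1$.

\begin{theorem}\label{the:1}
Let $\nu=1/2$ and assume one of the following.
\begin{enumerate}
\item[(A)] Every trapped ray meets $\{\sigma\ne0\}$, and no point of
$\supp\sigma$ is self-focal.
\item[(B)] The matrix $a$ is arbitrary and $\sigma=\kappa\sigma_0$, where
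$\sigma_0\in C_c^\infty$ is radial, $\sigma_0=1$ on $B_{r_0+2}$, and
$\kappa\ge\kappa_0(a,\sigma_0)$.
\end{enumerate}
Then almost surely there exist $k_0$ and $C$ such that the solution of
\eqref{eq:helm} satisfies \eqref{eq:main} for all $k\ge k_0$, all
$\varepsilon\ne0$ and all $f\in Y^*$.
\end{theorem}

The exponent $1/2$ cannot be increased.

\begin{theorem}\label{the:2}
Let $\nu>1/2$ and let $\sigma$ be arbitrary. Then, almost surely,
\eqref{eq:main} holds uniformly for large $k$ and $\varepsilon\neq0$ if and only if
no ray is trapped.
\end{theorem}

\begin{remark}[Condition (A)]
Condition (A) allows $\sigma$ to be arbitrarily small. Its first half is the
geometric control condition \cite{RT}, with the rough region in the role of a
damping. It is essentially necessary, since a Gaussian beam on a trapped ray at
positive distance from $\supp\sigma$ does not see $\rho$.

The second half can be achieved by a $C^\infty$-small change of $a$. Indeed,
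metrics without self-focal points are residual on any compact manifold
\cite[Theorem 1.4 and its proof]{SZ}. Apply this on a large torus, keep the new
metric on $B_{r_0+2}$ and glue it to the Euclidean one further out. Then $|x|^2$
stays strictly convex for $|x|\ge r_0$, so loops based in $B_{r_0+1}$ do not leave
that ball. Thus (A) holds for every $\sigma\in C_c^\infty(B_{r_0+1})$ without zeros
in $\overline B_{r_0}$.
\end{remark}

\begin{remark}[Scope]
A smooth positive factor in $\rho$, equal to $1$ outside a compact set, can be
absorbed in the function $\phi_<$ of Proposition \ref{pro:liou}. Hence the theorems
apply to weighted Laplace--Beltrami operators as well. We do not treat bounded
frequencies, obstacles, the range $\nu<1/2$, or small $\sigma$ in the presence of
self-focal points.
\end{remark}

\begin{remark}[The method]
The part of $\zeta$ at scale $1/k$ scatters a wave of frequency $k$ into all
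directions, at a rate of order $k^{1-2\nu}$. For $\nu=1/2$ one therefore expects
the rays to be replaced by a radiative transfer equation \cite{RPK,EY} which is
independent of $k$. This equation has no trapping, and we construct a Morawetz
multiplier for it.

A kinetic limit describes a given wave, whereas \eqref{eq:main} concerns the worst
wave for a given medium. To obtain a bound in operator norm we use the multiplier in
a model where the Gaussian variables are replaced by free semicircular ones. We then
return to $L$ by the intrinsic freeness theorem of Bandeira, Boedihardjo and van
Handel \cite{BBH}.

The Fock space treatment of the free model is in the spirit of Lehner \cite{Le}.
The noncommutative Khintchine inequality and self-consistent equations were applied
to the Anderson model by Black, Drogin and Hern\'andez \cite{BDH1,BDH2}. The role of
returning rays for point sources was identified by Castella \cite{Ca}, Bony
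\cite{Bo} and Royer \cite{Ro}; Lemma \ref{lem:return} is a uniform variant of
their results.
\end{remark}

\subsection{Applications}
Assume the hypotheses of Theorem \ref{the:1}. Let $s>1/2$ and
$\Pi_0=\one{[k_0^2,\infty)}(L)$. The following statements hold almost surely.

\begin{corollary}\label{cor:1}
The spectrum of $L$ in $[k_0^2,\infty)$ is purely absolutely continuous, and
\[
  \|\bra x^{-s}L^{1/4}e^{itL}\Pi_0f\|_{L^2(\R\times\R^n)}\lesssim\|f\|_{L^2}.
\]
On bounded time intervals the same estimate holds without $\Pi_0$.
\end{corollary}

\begin{corollary}\label{cor:2}
The wave flow satisfies
\[
  \|\bra x^{-s}e^{it\sqrt L}\Pi_0f\|_{L^2(\R\times\R^n)}\lesssim\|f\|_{L^2}.
\]
\end{corollary}

In particular, the necessity of nontrapping for local smoothing and for integrated
local energy decay does not extend to H\"older continuous densities.

\section{Basic identities}

Let $k$ be large, $h=1/k$, and
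\[
  A=-\nabla\cdot(a\nabla),\quad P=h^2A-1,\quad H=P/h,\quad
  \Lambda=\bra H,\quad R_\lambda=(H-i\lambda)^{-1}.
\]
We write $\Op$ for the semiclassical Weyl quantization and $S(1)$ for the symbols
with all derivatives bounded \cite{Zw}. The letters $\D,\D'$ stand for any of
$1,hD_1,\dots,hD_n$. Unmarked norms are $L^2$ or operator norms. Fix $r_1\ge r_0$
with $\supp\sigma\subset B_{r_1}$, and a smooth $W$ with
\[
  0\le W\le1,\qquad W=0\text{ on }B_{r_1+4},\qquad W=1\text{ outside }B_{r_1+5}.
\]

\begin{proposition}
For real $\psi$ we have
\begin{equation}\label{eq:mor}
  \Re\bra{Au,\,2a\nabla\psi\cdot\nabla u-(A\psi)u}
  =\int\alpha\nabla u\cdot\nabla\bar u-\frac12\int(A^2\psi)|u|^2,
\end{equation}
where $\alpha=2a(\partial^2\psi)a+O(|\nabla\psi|)$. If $m\in C_c^\infty(\R^{2n})$
and $e$ is a real symbol which is constant outside a compact set, then
\begin{equation}\label{eq:transp}
  \Im\bra{\Op(e)w,(H-\Op(m)-iW)w}=\bra{\Op(b)w,w}+O(h)\|w\|^2,
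\end{equation}
where $b=(\Im m+W)e-Xe$.
\end{proposition}

\begin{proof}
The first identity is the integrated form of \cite[Proposition 2.1]{CDL}. The
second follows from $\frac1{2i}[H,\Op(e)]=-\Op(Xe)+O(h)$ and the product formula.
\end{proof}

\begin{proposition}\label{pro:liou}
Let $\sigma\zeta=\phi_<+\phi_>$, with both terms supported in $B_{r_1}$ and
$\phi_<$ smooth. Put $\beta=\nabla\phi_<$. The quadratic form of
$h(L-k^2)-iW$ on $L^2(\rho\,dx)$, evaluated at $u=e^{-\phi_<}v$, equals
\begin{equation}\label{eq:liou}
\begin{split}
  &\bra{(H-iW)v,v}+h\int\big(\nabla\cdot(a\beta)+a\beta\cdot\beta\big)|v|^2\\
  &\quad+h\int(e^{2\phi_>}-1)\big(a\nabla v\cdot\nabla\bar v-k^2|v|^2
  -a\beta\cdot\nabla|v|^2+a\beta\cdot\beta\,|v|^2\big).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Insert $\nabla u=e^{-\phi_<}(\nabla v-\beta v)$ and integrate by parts.
\end{proof}

Finally, let $V=\sum g_iV_i$, where the $g_i$ are independent standard Gaussians
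and the $V_i$ are symmetric operators. Put
\[
  \cS(T)=\E\,VTV=\sum V_iTV_i .
\]
Let $\ell_i$ be the creation operators on the full Fock space, so that
$\ell_i^*\ell_j=\delta_{ij}$ and the $\ell_i+\ell_i^*$ form a free semicircular
family. The \emph{free model} of $V$ is
\[
  V_{\rm free}=\cc+\cc^*,\qquad \cc=\sum V_i\otimes\ell_i .
\]
We identify $T$ with $T\otimes1$. Then $\cc^*T\cc=\cS(T)$. This gives
$\|V_{\rm free}\|\le2\|\E V^2\|^{1/2}$ and, for invertible $G$,
\begin{gather}
  (1+\cc^*G)\,G^{-1}(1+G\cc)=G^{-1}+V_{\rm free}+\cS(G),\label{eq:fock}\\
  (G\cc)^*B\,(G\cc)=\cS(G^*BG).\label{eq:fock2}
\end{gather}

\section{Morrey--Campanato type norms and their properties}

For an operator $T$ we put $[T]_r=\sup\|\one QT\one{Q'}\|$, the supremum being
over all pairs of cubes of side $r$. The first lemma is a local version of the
estimates in \cite{PV,CDL}.

\begin{lemma}\label{lem:MC}
Let $1\le\lambda\le k$, and let $Q,Q'$ be cubes of sides $r,r'\ge h$. Then
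\[
  \|\one QR_\lambda\one{Q'}\|\lesssim\sqrt{rr'},\qquad
  \|R_\lambda\one Q\|+\|\one QR_\lambda\|\lesssim\sqrt{r/\lambda}.
\]
\end{lemma}

\begin{proof}
Let $u=R_\lambda f$ and $U=|u|+h|\nabla u|$. The real and imaginary parts of
$\bra{f,u}$ give $\lambda\|U\|^2\lesssim J:=\int|f|U$. For a large constant $K$, let
$\mathcal N$ be the supremum of $r^{-1}\int_{B(y,r)}U^2$ over all $y$ and all
$r\ge Kh$. Radii $r\ge1$ contribute $O(J)$.

For $Kh\le r\le1$ we use \eqref{eq:mor} with $\psi=(r^2+|x-y|^2)^{1/2}$. We have
$\alpha\ge cr^2\psi^{-3}-C$, $|A\psi|\lesssim1/r$, $|A^2\psi|\lesssim\psi^{-3}+1$ and
$\int\psi^{-3}|u|^2\lesssim r^{-2}\mathcal N$. Since $Au=(k^2+ik\lambda)u+kf$, we get
\[
  r^{-1}\int_{B(y,r)}h^2|\nabla u|^2\lesssim K^{-2}\mathcal N+\lambda\|U\|^2+J .
\]
Testing the equation with $u$ times a cutoff gives
\[
  \int_{B(y,r/2)}|u|^2\lesssim\int_{B(y,r)}\big(h^2|\nabla u|^2+K^{-2}|u|^2+h|fu|\big).
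\]
Hence $\mathcal N\lesssim K^{-2}\mathcal N+J$, and so $\mathcal N\lesssim J$. If $f$
is supported in $Q'$, then $J\lesssim\|f\|(r'\mathcal N)^{1/2}$. Therefore
$\mathcal N+\lambda\|u\|^2\lesssim r'\|f\|^2$. Complex conjugation gives the same
bounds for $R_\lambda^*$.
\end{proof}

Fix $\vartheta\in C_c^\infty((-\frac12,\frac12);[0,1])$ equal to $1$ near $0$, and put
\[
  \Theta=\vartheta(P),\qquad N=\Lambda^{1/4}\bra P^{1/4},\qquad
  \tn T=\|N^{-1}TN^{-1}\| .
\]
Then $1\le N^2\le\Lambda$, both $N$ and $\Lambda^{1/2}$ have domain $H^1$, and
\begin{equation}\label{eq:off}
  \|\D N^{-1}\|\lesssim1,\quad
  \|\D(1-\Theta)N^{-1}\|\lesssim h^{1/4},\quad
  \|\D(1-\Theta)\Lambda^{-1/2}\|\lesssim h^{1/2}.
\end{equation}
In particular $\tn{T-\Theta T\Theta}\lesssim h^{1/4}\|T\|$. The same is true for
narrower cutoffs. So G\aa rding's inequality gives, for real $g\in S(1)$,
\begin{equation}\label{eq:gard}
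  g\ge0\text{ on }\Sigma\quad\Longrightarrow\quad\Op(g)\ge-o(1)N^2
  \quad(h\to0).
\end{equation}
For $g\in S(1)$ and cubes of side $r\ge h$ we also have
\begin{equation}\label{eq:ploc}
  \|\one Q\Op(g)\one{Q'}\|\le C_g\bra{\operatorname{dist}(Q,Q')/r}^{-n-1},
\end{equation}
where $C_g$ is a fixed seminorm of $g$. For $1\le t<2$ we have
$\Lambda^{-t}\lesssim h^t+\sum\lambda^{2-t}R_\lambda^*R_\lambda$, the sum being over
dyadic $\lambda\in[1,k]$. We combine this with Lemma \ref{lem:MC}, with
\eqref{eq:off}, and with \eqref{eq:ploc} for $\D\Theta$, and obtain
\begin{equation}\label{eq:locL}
  [\Lambda^{-3/2}]_r\lesssim r,\qquad
  [\D\Lambda^{-1}\D']_r\lesssim r\log k\qquad(r\ge h).
\end{equation}

\begin{lemma}\label{lem:schur}
Let $c$ be a Schwartz function and $Q_i=r(i+[0,1)^n)$, $i\in\mathbb Z^n$. The
operator with kernel $c((x-y)/r)\,T(x,y)$ has norm at most
\[
  C_c\sum_{j\in\mathbb Z^n}\bra j^{-n-1}\sup_i\|\one{Q_{i+j}}T\one{Q_i}\|
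  \lesssim C_c[T]_r,
\]
where $C_c$ is a fixed Schwartz seminorm of $c$.
\end{lemma}

\begin{proof}
On $Q_{i+j}\times Q_i$ we may replace $c$ by its product with a bump function
centered at $j$. The Fourier transform of this product has $L^1$ norm at most
$C_c\bra j^{-n-1}$. Multiplying a kernel by $e^{iq\cdot(x-y)}$ preserves its
operator norm. For fixed $j$ the blocks are orthogonal, and we sum over $j$.
\end{proof}

We shall use two standard short time facts. Fix a small $t_0<1/4$ such that all
geodesic loops are longer than $2t_0$.

\smallskip
(F1) \emph{Let $g_1,g_2\in S(1)$, with $g_1$ supported where $|\xi|\simeq1$. Let
$Q,Q'$ be cubes of side $h$ at distance $O(h)$. Then, for $|s|\le t_0/h$,}
\[
  \|\one Q\Op(g_1)e^{isP}\Op(g_2)\one{Q'}\|=O(\bra s^{-3}).
\]
Indeed, in the parametrix \cite[Theorem 10.4]{Zw} the frequency gradient of the
phase is $(x-y)/h+s(\partial_\xi p+O(t_0))$, and one integrates by parts.

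\smallskip
(F2) \emph{Let $\varphi$ be a Schwartz function with
$\supp\hat\varphi\subset(-t_0,t_0)$, let $j\ge1$, and let $d$ be the geodesic
distance. The kernel of $\varphi_j=\varphi(\sqrt A-j)+\varphi(-\sqrt A-j)$ is
supported in $\{d\le t_0\}$, and its derivatives of order $l$ are $O(j^{n-1+l})$.
For $d\ge1/j$ it equals $\sum_\pm e^{\pm ijd}\alpha_\pm$, with
$|\partial^l\alpha_\pm|\lesssim(j/d)^{(n-1)/2}d^{-l}$.}
This follows from the Hadamard parametrix; see \cite[\S17.4--17.5]{Ho}.

\smallskip
The next lemma replaces the Euclidean end by the absorbing potential $W$.
Reductions of this type are well known, and the proof needs no regularity of
$\rho$.

\begin{lemma}\label{lem:glue}
Let $\log\rho$ be bounded and supported in $B_{r_1}$. Then \eqref{eq:main} holds
uniformly for large $k$ and $\varepsilon\ne0$ if and only if
\begin{equation}\label{eq:cap}
  k\|u\|\le C\|(L-k^2-ikW)u\|,\qquad u\in D(L),
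\end{equation}
holds uniformly for all large $k$ with $k^2\in\mathbb N$.
\end{lemma}

\begin{proof}
Let $\chi_j$ be a cutoff equal to $1$ on $B_{r_1+j}$ and supported in
$B_{r_1+j+1}$. Local norms of gradients are always estimated by Caccioppoli's
inequality.

Assume \eqref{eq:cap}. It extends to all large real $k$, since a bounded change of
$k^2$ is harmless. By conjugation we may take $z=k^2+i\varepsilon$ with
$\varepsilon>0$. We may also take $\varepsilon\le ck$ with $c$ small, since
otherwise the spectral theorem suffices. Let $\mathcal R(z)=(-\Delta-z)^{-1}$.

First let $\supp f\subset B_{r_1+1}$. Then $(1-\chi_1)v=\mathcal R(z)F$, where
$F=[\Delta,\chi_1]v$ and $\|F\|\lesssim k\|\chi_3v\|+\|f\|$. Put
$\Omega=\{r_1+\frac52<|x|<r_1+5\}$. By \eqref{eq:cap},
\[
  \|\chi_3v\|\lesssim h\|f\|+\|v\|_{L^2(\Omega)} .
\]
The explicit kernels show that, near $\Omega$ and modulo $O(h^\infty)\|F\|$, the
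functions $\mathcal R(z)F$ and $\mathcal R(\bar z)F$ are microlocalized in
$\{x\cdot\xi\ge c'\}$ and $\{x\cdot\xi\le-c'\}$ respectively, with $c'>0$. So on
$\Omega$ the first is obtained from their difference by a pseudodifferential
cutoff. The operator $\Im\mathcal R(z)$ is nonnegative and
$\|\chi_6\Im\mathcal R(z)\chi_6\|\lesssim h$. Hence
\[
  \|\chi_6\Im\mathcal R(z)F\|^2\lesssim h\bra{\Im\mathcal R(z)F,F}
  =h\varepsilon\|\mathcal R(z)F\|^2\lesssim h\|f\|\|\chi_3v\| .
\]
Altogether
$\|\chi_3v\|\lesssim h\|f\|+(h\|f\|\|\chi_3v\|)^{1/2}+h^2\|F\|$, so that
$\|\chi_3v\|\lesssim h\|f\|$. The free estimate for $\mathcal R(z)F$ now gives
\eqref{eq:main}. For general $f$, subtract $(1-\chi_0)\mathcal R(z)f$ from $v$. The
new source is $\chi_0f-[\Delta,\chi_0]\mathcal R(z)f$. It is supported in
$B_{r_1+1}$ and has norm $O(\|f\|_{Y^*})$.

Conversely, let $f=(L-k^2-ikW)u$. Then $k\|W^{1/2}u\|^2\lesssim\|f\|\|u\|$.
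Applying \eqref{eq:main} to $\chi_6u$ and letting $\varepsilon\to0$, we get
$k\|u\|\lesssim\|f\|+k\|W^{1/2}u\|$. This gives \eqref{eq:cap}.
\end{proof}

\section{Proof of the Theorems}

We prove \eqref{eq:cap} for a fixed large $k$ \emph{with overwhelming probability},
that is, outside an event of probability $O(k^{-j})$ for every $j$. We take
$\nu=1/2$ until Section \ref{sub:thm2}.

\subsection{Notations}
Let $\mu\ge1$ run over $2^{\mathbb Z}k$. Let $\sum\chi(q/\mu)=1$ be a radial,
nonnegative Littlewood--Paley partition, the lowest piece collecting all the
remaining frequencies. Enlarging the probability space, we write
$\zeta=\sum\zeta_\mu$. The $\zeta_\mu$ are independent stationary Gaussian fields
with spectral densities $\chi(q/\mu)\bra q^{-n-2\nu}$. The covariance of $\zeta_\mu$
is $\mu^{-2\nu}c_\mu(\mu(x-y))$, with $c_\mu$ bounded in the Schwartz class.

Let $\gamma>0$ be a small number, fixed in Lemma \ref{lem:v}. Let $\delta$ be a small
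dyadic number, fixed in Proposition \ref{pro:free}. We single out three bands:
\[
  \mathrm I:\ k^{1-\gamma}\le\mu<\delta k,\qquad
  \mathrm{II}:\ \delta k\le\mu\le k/\delta,\qquad
  \mathrm{III}:\ k/\delta<\mu\le k^{1+\gamma}.
\]
With summation over $j,l$, define
\[
  V_\mu=
  \begin{cases}
    h\sigma a_{jl}\partial_j\partial_l\zeta_\mu&\text{in I and II},\\
    2h^{-1}\big(hD_j\,\sigma\zeta_\mu a_{jl}\,hD_l-\sigma\zeta_\mu\big)&\text{in III}.
  \end{cases}
\]
Let $V=\sum V_\mu$. The map $\cS$ of Section 2 splits as
$\cS=\sum\cS_\mu=\cS_{\rm I}+\cS_{\rm II}+\cS_{\rm III}$. We also put
\[
  \zeta_<=\sum_{\mu\le k/\delta}\zeta_\mu,\qquad \zeta_>=\zeta-\zeta_<,\qquad
  Z=h\sigma^2\,\E\,(a\nabla\zeta_<\cdot\nabla\zeta_<).
\]

For a random operator or function, $\|\cdot\|_{\mathbb P}$ is the $L^{\log k}$ norm,
on the probability space, of its operator norm or of its supremum on $B_{r_1}$. By
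Markov's inequality, that norm or supremum is at most
$k^{\epsilon}\|\cdot\|_{\mathbb P}$ with overwhelming probability, for each
$\epsilon>0$. The sign $\lessapprox$ hides powers of $\log(k+\mu)$. The usual bound
for Gaussian suprema reads
\begin{equation}\label{eq:sup}
  \|\partial^\alpha\zeta_\mu\|_{\mathbb P}\lessapprox\mu^{|\alpha|-\nu}.
\end{equation}
We use two results on Gaussian operators $\bX=\sum g_iA_i$.

\smallskip
(G1) \emph{If $\|\E\bX^*\bX\|+\|\E\bX\bX^*\|\le\mathrm s^2$ and
$\E\|\bX\|_{HS}^2\le k^C\mathrm s^2$, then
$\|\bX\|_{\mathbb P}\lesssim\mathrm s\sqrt{\log k}$.}
This is the noncommutative Khintchine inequality \cite[\S9.8]{Pi} in the Schatten
class of order $\log k$.

\smallskip
(G2) \emph{Let $A_0$ and the $A_i$ be selfadjoint $d\times d$ matrices, and put}
\[
  \mathrm s(\bX)^2=\|\E\bX^2\|,\qquad
  \mathrm v(\bX)=\sup\Big\{\big\|\sum t_iA_i\big\|_{HS}:\sum|t_i|^2\le1\Big\}.
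\]
\emph{With probability at least $1-e^{-t^2}$, the spectrum of $A_0+\bX$ lies within
distance $C(\sqrt{\mathrm{sv}}\,(\log d)^{3/4}+\mathrm vt)$ of the spectrum of
$A_0+\bX_{\rm free}$, where $C$ is universal.}
This is the main theorem of \cite[\S2.1]{BBH}.

\subsection{Estimate of the nonlinear terms in $\zeta$}

\begin{lemma}\label{lem:nck}
Let $F$ be a bounded deterministic function supported in $B_{r_1}$. Then
\[
  \|\Lambda^{-1/2}\D\,F(\partial^\alpha\zeta_\mu)\,\D'\Lambda^{-1/2}\|_{\mathbb P}
  \lessapprox\|F\|_\infty\,\mu^{|\alpha|-\nu}\min(\mu,k)^{-1/2}.
\]
For $\mu'\le\mu$ the same bound holds, with an extra factor $\mu'^{|\alpha'|-\nu}$,
if $\partial^\alpha\zeta_\mu$ is replaced by
$\partial^\alpha\zeta_\mu\,\partial^{\alpha'}\zeta_{\mu'}$ minus its expectation.
\end{lemma}

\begin{proof}
Call the operator $\bX$. Lemma \ref{lem:schur} with $r=1/\mu$ and \eqref{eq:locL}
bound $\E\bX^*\bX$ and $\E\bX\bX^*$ by
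$C\|F\|_\infty^2\mu^{2|\alpha|-2\nu}\max(1/\mu,h)\log k$. The Hilbert--Schmidt norm of
$\one{B_{r_1}}\D\Theta$ is at most $k^C$. So (G1) applies to $\Theta\bX$ and to
$(1-\Theta)\bX\Theta$. By \eqref{eq:off}, the remaining block has norm
$O(h\|F\partial^\alpha\zeta_\mu\|_\infty)$, and we use \eqref{eq:sup}.

For a product with $\mu'<\mu$, condition on $\zeta_{\mu'}$ and include its
derivative in $F$. If $\mu'=\mu$, the operator is $q(\zeta_\mu,\zeta_\mu)-\E q$ for a
symmetric bilinear map $q$. By Jensen's inequality we may replace $\E q$ by
$q(\zeta_\mu',\zeta_\mu')$, where $\zeta_\mu'$ is an independent copy. The difference
is $q(\zeta_\mu+\zeta_\mu',\zeta_\mu-\zeta_\mu')$, and its arguments are independent.
\end{proof}

\begin{proposition}\label{pro:red}
Take $\phi_<=\sigma\zeta_<$ and $\phi_>=\sigma\zeta_>$. With overwhelming
probability $\|\phi_>\|_\infty\le h^{1/3}$, and \eqref{eq:liou} is the form of
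\[
  H+Z-iW+V+\mathcal E,\qquad
  \|\Lambda^{-1/2}\mathcal E\Lambda^{-1/2}\|\le h^{\gamma/3}.
\]
\end{proposition}

\begin{proof}
Each term after the first in \eqref{eq:liou} is a sum of operators $\D F\D'$. Between
two factors $\Lambda^{-1/2}$, such an operator has norm $O(\|F\|_\infty)$. By
\eqref{eq:sup}, $\|\phi_>\|_{\mathbb P}\lessapprox h^{1/2}$ and
$\|\beta\|_{\mathbb P}\lessapprox h^{-1/2}$. We expand
$e^{2\phi_>}-1=2\phi_>+2\phi_>^2+O(|\phi_>|^3)$. The terms of degree at least three
in $\zeta$ have coefficients $O(h^{1/3})$ with overwhelming probability. So do the
terms in which a derivative falls on $\sigma$ or $a$.

The remaining linear terms are $V$ and the analogous terms with $\mu$ outside the
three bands. By Lemma \ref{lem:nck} the latter contribute, up to logarithms,
\[
  \sum_{\mu<k^{1-\gamma}}h\mu+\sum_{\mu>k^{1+\gamma}}(k/\mu)^{1/2}
  \lesssim h^{\gamma/2}.
\]

The remaining quadratic terms have coefficients of the types
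$h\,\partial\zeta_<\partial\zeta_<$, $\zeta_>\partial\zeta_<$ and $h^{-1}\zeta_>^2$.
Summing the second bound of Lemma \ref{lem:nck} over $\mu,\mu'$, we see that each
differs from its expectation by $\lessapprox h^{1/2}$. The first expectation is $Z$
and the second vanishes. Since $\E\zeta_>^2=O(h)$, the third is a bounded multiple
of $\sigma^2P$, modulo terms $O(h)\D$. Finally,
\[
  |\bra{Pv,\sigma^2v'}|\le\||P|^{1/2}v\|\,\||P|^{1/2}\sigma^2v'\|
  \lesssim h^{1/2}\|\Lambda^{1/2}v\|\|\Lambda^{1/2}v'\|.\qedhere
\]
\end{proof}

\subsection{Choice of the multiplier $e$}
Let $d\eta$ denote the Leray measure of $p(x,\cdot)$ on $\Sigma_x$. The collision
operator and the generator of radiative transfer are
\[
  \mathcal CF(x,\xi)=\pi\int_{\Sigma_x}
  \frac{\big(a(\xi-\eta)\cdot(\xi-\eta)\big)^2}{|\xi-\eta|^{n+1}}
  \big(F(x,\eta)-F(x,\xi)\big)d\eta,\qquad
  \mathcal L=X+\sigma^2\mathcal C .
\]

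\begin{lemma}\label{lem:e}
Under (A) or (B) there is a smooth symbol $e\ge0$, constant outside a compact set,
such that
\begin{equation}\label{eq:e}
  We-\mathcal Le\ge2\quad\text{on }\Sigma .
\end{equation}
Under (B), $e$ and each of its derivatives are $O(\kappa^2)$.
\end{lemma}

\begin{proof}
Let $\Sigma'=\Sigma\cap\{|x|\le r_1+7\}$. It is enough to find a smooth $F$ and a
number $t$ with $\mathcal LF+tW\ge2$ on $\Sigma'$. Indeed, we can then extend $F$
with compact support in $\xi$ and take $e=K-\chi_5F$ with $K$ large.

\emph{Case} (A). Suppose that no function $\mathcal LF+tW$ is positive on
$\Sigma'$. By the Hahn--Banach theorem, some probability measure $\mathfrak m$ on
$\Sigma'$ annihilates $W$ and all the $\mathcal LF$. Thus
$X\mathfrak m+\Gamma_0\mathfrak m=\mathfrak g$, where $\Gamma_0$ is the total
scattering rate and $\mathfrak g\ge0$ is the gain term. It follows that
$\supp\mathfrak m$ is forward invariant and contains $\supp\mathfrak g$. Being
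compact, $\supp\mathfrak m$ contains a trapped ray, and hence a point over some $x$
with $\sigma(x)\ne0$. The kernel of $\mathcal C$ is positive off the diagonal, so
$\Sigma_x\subset\supp\mathfrak g\subset\supp\mathfrak m$. But a minimizing geodesic
from $x$ to a distant point leaves $\Sigma'$. This is a contradiction.

\emph{Case} (B). On each fibre $-\mathcal C$ is symmetric and nonnegative, and it
vanishes only on constants. It is a positive function plus a pseudodifferential
operator of order $-2$, and it depends smoothly on $x$. Hence $\mathcal C^{-1}$ acts
on smooth functions with fibre mean zero.

For $\psi=\psi(x)$ put $F_1=-\mathcal C^{-1}X\psi$, and let $\mathcal D\psi$ be the
fibre mean of $XF_1$. Then $\mathcal D$ is a second order operator. Its principal
coefficients are the means of $(a\xi)_j(-\mathcal C)^{-1}(a\xi)_l$, and they form a
positive definite matrix. For $|x|\ge r_0$, rotation invariance gives
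$XF_1=c\,\partial^2\psi\,\xi\cdot\xi$ with $c>0$.

Choose $\psi=\tilde\chi e^{K_1x_1}+K_2\psi_1(|x|)$. Here
$\tilde\chi\in C_c^\infty(B_{r_0+1})$ equals $1$ on $B_{r_0+1/2}$, while $\psi_1=0$
on $[0,r_0]$ and $\psi_1''>0$ on $(r_0,\infty)$. Taking first $K_1$ and then $K_2$
large, we get $\mathcal D\psi>0$ everywhere and $XF_1>0$ for $|x|\ge r_0+1$.

Where $\sigma_0\ne1$, both $\psi$ and $\sigma_0$ are radial. So there is $\Psi$ with
$\nabla\Psi=\sigma_0^2\nabla\psi$. Let $F_2=\mathcal C^{-1}(\mathcal D\psi-XF_1)$, and
let $\hat\chi\in C_c^\infty(B_{r_0+2};[0,1])$ equal $1$ on $B_{r_0+1}$. Then
\[
  \mathcal L\big(\kappa^2\Psi+F_1+\kappa^{-2}\hat\chi F_2\big)
  =\hat\chi\,\mathcal D\psi+(1-\hat\chi)XF_1+O(\kappa^{-2}).
\]
For large $\kappa$ this is bounded below on $\Sigma'$ by a positive constant
independent of $\kappa$.
\end{proof}

From now on $M\ge2$ is a bound for $\sigma^2$, and for $e$ and its derivatives up to
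a fixed large order. Under (B) we take $M\simeq\kappa^2$. \emph{The constants $C,c$ do
not depend on $M$, $\kappa$ or $\delta$.} The symbols $o(\cdot)$ and $O(\cdot)$ refer
to $h\to0$ and may depend on all other parameters. All statements are for
sufficiently small $h$.

\subsection{Estimate of the damped resolvent}
The function $\chi_{\rm II}(q)=\sum_{\mu\in\rm II}\chi(kq/\mu)$ does not depend on
$k$. For $g=1$ and $g=e$ we define the smooth symbols
\begin{gather*}
  m_g(x,\xi)=\sigma^2\int\chi_{\rm II}(q)\frac{(aq\cdot q)^2}{|q|^{n+1}}\,
  \frac g{p-i0}(x,\xi-q)\,dq,\\
  Z_0=\sigma^2\int\chi_{\rm II}(q)\frac{aq\cdot q}{|q|^{n+1}}\,dq,\qquad
  m=\vartheta(p)(m_1-Z_0),\qquad\Gamma=\Im m .
\end{gather*}
By scaling, $|Z-Z_0|\le CM\delta$.

We claim that $|m|\le CM$. A dyadic piece $|q|\simeq t\lesssim1$ contributes at
most $CMt$. For large $q$ we have
\[
  \frac{(aq\cdot q)^2}{p(x,\xi-q)}-aq\cdot q=2a\xi\cdot q+\text{a bounded term}.
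\]
The odd part integrates to zero, so a piece $|q|\simeq t\gg1$ contributes at most
$CM/t$. This proves the claim.

On $\Sigma$ we have $\Gamma\ge c\sigma^2$ and $\Im m_e\ge0$. Also
$\Im m_e-\Gamma e$ differs there from $\sigma^2\mathcal Ce$ by at most
$CM^2\delta^2$. Hence, for $\delta\le M^{-C}$, \eqref{eq:e} gives
\begin{equation}\label{eq:b}
  1+\Im m_e\le b:=(\Gamma+W)e-Xe\le M^C\quad\text{on }\Sigma .
\end{equation}

\begin{lemma}\label{lem:G}
The operator $G=(H-\Op(m)-iW)^{-1}$ exists. For cubes of sides $r,r'\ge h$,
\begin{gather*}
  \|\one QG\one{Q'}\|\le M^C\sqrt{rr'},\qquad\|G\one Q\|\le M^C\sqrt r,\\
  \|\Lambda^{1/2}G\Lambda^{1/2}\|\le M^C,\qquad G^*N^2G\le M^C\Lambda^{-2}N^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $f=(H-\Op(m)-iW)w$. By \eqref{eq:transp}, \eqref{eq:b} and \eqref{eq:gard},
\[
  \|w\|^2\le CM\|w\|\|f\|+o(1)\|Nw\|^2 .
\]
Since $\|Nw\|\le\|\Lambda w\|\le\|f\|+CM\|w\|$, we get $\|w\|\le CM\|f\|$. The symbol
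$m$ is even in $\xi$, so the adjoint operator is the complex conjugate one and
satisfies the same estimate. Thus $G$ exists and $\|G\|\le CM$. The resolvent
identity, used twice, gives $G=R_1+R_1TR_1$ with $\|T\|\le M^C$. All the claims
follow from this formula and Lemma \ref{lem:MC}.
\end{proof}

\subsection{Estimate of the returning waves}
The next lemma says that, at the scale of the wavelength, $G$ is the outgoing
resolvent of the operator with frozen coefficients.

\begin{lemma}\label{lem:return}
Fix $l$. Let $Q,Q'$ range over pairs of cubes of side $h$ lying in a common ball
$B(y,lh)$ with $y\in\supp\sigma$. Then
\[
  \limsup_{\theta\to0}\ \limsup_{h\to0}\ \sup_{Q,Q'}\
  h^{-1}\|\one Q(G-R_{\theta/h})\one{Q'}\|\le\epsilon_*,
\]
where $\epsilon_*=0$ under (A) and $\epsilon_*=M^Ce^{-\kappa/2}$ under (B).
\end{lemma}

\begin{proof}
Fix $\lambda\ge1$ independent of $h$.

\emph{Step 1.} We compare $R_\lambda$ with $R_{\theta/h}$. First,
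$\|(1-\Theta)(R_\lambda-R_{\theta/h})\|\le C\theta h$. Next, write
$\Theta R_\lambda=i\int_0^\infty e^{-\lambda t}\Theta e^{-itH}dt$ and split the
integral smoothly into the ranges $t\le t_0$ and $t\ge t_0/2$. The second part is a
function of $H$ bounded by $Ce^{-c\lambda}\Lambda^{-2}$. By Lemma \ref{lem:MC}, its
$[\cdot]_h$ norm is at most $Ce^{-c\lambda}h$. The same holds with $\theta/h$ in
place of $\lambda$. By (F1), the difference of the first parts contributes at most
$C_l\int(\theta t/h)\bra{t/h}^{-3}dt$. Hence
\[
  h^{-1}\|\one Q(R_\lambda-R_{\theta/h})\one{Q'}\|\le C_l\theta+Ce^{-c\lambda}.
\]

\emph{Step 2.} We have $G-R_\lambda=R_\lambda(\Op(m)+iW)G-i\lambda R_\lambda G$. By
Lemmas \ref{lem:MC} and \ref{lem:G}, the first term has $[\cdot]_h$ norm at most
$M^C\lambda^{-1/2}h$. So the limit in the statement is at most
\begin{equation}\label{eq:ret}
  M^C\lambda^{-1/2}+\lambda\limsup_{h\to0}\,\sup|\bra{w,w'}|,\qquad
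  w=h^{-1/2}Gf,\quad w'=h^{-1/2}R_\lambda^*f' ,
\end{equation}
where $f,f'$ are unit vectors supported in $Q',Q$. Note that $\|w\|+\|w'\|\le M^C$.

Pass to a sequence along which the cubes converge to some $x_0\in\supp\sigma$ and
$w,w'$ have semiclassical measures $\mathfrak m,\mathfrak m'$. For any cutoff like
$\Theta$, the norms of $(1-\Theta)w$ and $(1-\Theta)w'$ are $O(h^{1/2})$. Commuting a
spatial cutoff through $H+i\lambda$ shows that $\|w'\|_{L^2(|x|>R)}=O(1/R)$. Hence the
measures live on $\Sigma$, and for every Borel set $B$
\begin{equation}\label{eq:cross}
  \limsup|\bra{w,w'}|\le M^C\big(\mathfrak m(B)^{1/2}+\mathfrak m'(\Sigma\setminus B)^{1/2}\big).
\end{equation}
The first bound of Lemma \ref{lem:G} gives $\mathfrak m(\Sigma_{x_0})=0$. Away from
$\Sigma_{x_0}$, \eqref{eq:transp} and its analogue for $H+i\lambda$ give
\[
  X\mathfrak m+(\Gamma+W)\mathfrak m=0,\qquad X\mathfrak m'=\lambda\mathfrak m' .
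\]
Thus, if the backward orbits of length $T$ from $B$ avoid $x_0$,
\begin{equation}\label{eq:decay}
  \mathfrak m(B)\le M^C\sup_B\,\exp\Big(-\int_0^T(\Gamma+W)\circ\Phi_{-t}\,dt\Big).
\end{equation}
Every half ray either escapes or accumulates on a trapped ray, and so it meets
$\{\sigma^2+W>0\}$. By compactness, the integral in \eqref{eq:decay} tends to
infinity with $T$, uniformly on $\Sigma$.

\emph{Step 3, case} (A). Fix $T$. The endpoints of the loops at $x_0$ of length at
most $2T$ form a compact null subset of $\Sigma_{x_0}$. Choose a real
$\omega(\xi)\in C_c^\infty$, supported near $\Sigma_{x_0}$ and equal to $1$ near this
subset, with $\int_{\Sigma_{x_0}}\omega^2$ as small as we like. Put
$w'_1=h^{-1/2}R_\lambda^*\omega(hD)f'$.

Let $\varphi\ge\bra\cdot^{-2}$ be integrable with
$\supp\hat\varphi\subset(-t_0,t_0)$. Then
\[
  \|w_1'\|^2\le\frac1{2\pi}\Big\|\int\hat\varphi(hs)\,
  \one Q\,\omega(hD)e^{isP}\omega(hD)\one Q\,ds\Big\| .
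\]
Rescale $Q$ to a unit cube. For fixed $s$, the operator in the integrand converges
in norm to the Fourier multiplier $\omega^2e^{isp(x_0,\cdot)}$ restricted to that
cube. By (F1) we may pass to the limit under the integral. The limit operator has a
kernel bounded by $C\int_{\Sigma_{x_0}}\omega^2$. So $\limsup\|w_1'\|$ is as small as
we like.

Now replace $w'$ by $w'-w_1'$. Its measure satisfies
$X\mathfrak m'=\lambda\mathfrak m'$ away from $K=\Sigma_{x_0}\cap\supp(1-\omega)$. For
$B=\bigcup_{0\le t\le T}\Phi_{-t}K$ we therefore have
$\mathfrak m'(\Sigma\setminus B)\le Ce^{-\lambda T}$. By the choice of $\omega$,
\eqref{eq:decay} applies to $B\setminus\Sigma_{x_0}$. Letting $T\to\infty$ in
\eqref{eq:cross} shows that $\bra{w,w'}\to0$. It remains to let
$\lambda\to\infty$ in \eqref{eq:ret}.

\emph{Step 4, case} (B). Take $B=\bigcup_{0\le t\le t_0}\Phi_{-t}\Sigma_{x_0}$, so
that $\mathfrak m'(\Sigma\setminus B)\le Ce^{-\lambda t_0}$. We claim that
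$\mathfrak m(B)\le M^Ce^{-c\kappa^2}$. If $|x_0|\le r_0+1$, this is \eqref{eq:decay}
for $B\setminus\Sigma_{x_0}$ with $T=t_0$, because $\Gamma\ge c\kappa^2$ over
$B_{r_0+2}$.

If $|x_0|>r_0+1$, the backward orbits from $B\setminus\Sigma_{x_0}$ are straight
lines until they reach $\overline B_{r_0}$. Those which never reach it never return
to $x_0$, and they carry no mass by \eqref{eq:decay}. The others reach it in bounded
time, after crossing the shell $r_0<|x|<r_0+\frac34$. Divide them into boundedly many
classes on which the arrival time lies in an interval $[T,T+\frac14]$. On each class
the orbits of length $T$ avoid $x_0$ and spend time at least $\frac12$ in the shell.
So \eqref{eq:decay} proves the claim.

The choice $\lambda=e^\kappa$ in \eqref{eq:ret} and \eqref{eq:cross} completes the
proof.
\end{proof}

\subsection{Estimate of the covariance terms}
We write $\epsilon$ for any quantity of the form
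$M^C(\delta+\delta^{-C}\epsilon_*)$.

\begin{lemma}\label{lem:cov}
We have
\begin{gather}
  \tn{\cS(\Lambda^{-1})}=O(\log k),\qquad
  \tn{\cS_{\rm III}(\Lambda^{-1})}\le CM\delta,\label{eq:cov1}\\
  \cS(G^*N^2G)\le M^C(1+\delta N^2),\label{eq:cov2}\\
  \tn{\cS(\Op(g)G)-\Op(m_g)}\le\epsilon\qquad(g=1,e).\label{eq:cov3}
\end{gather}
\end{lemma}

\begin{proof}
In bands I and II, Lemma \ref{lem:schur} gives
\begin{equation}\label{eq:Smu}
  \|\cS_\mu(T)\|\le CMh^2\mu^3\,[T]_{\max(h,1/\mu)} .
\end{equation}
Together with \eqref{eq:locL}, this shows that
$\|(\cS_{\rm I}+\cS_{\rm II})(\Lambda^{-1})\|=O(\log k)$.

The operator $\Theta$ localizes to frequencies $\lesssim k$. So there is $C_0$ such that
\begin{equation}\label{eq:mis}
  \|\Theta V_\mu\Theta\|_{\mathbb P}=O(h^\infty)\qquad\text{for }\mu\ge C_0k .
\end{equation}
We take $\delta<1/C_0$. In band III, \eqref{eq:mis} and \eqref{eq:off} give
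$\E\|\Lambda^{-1/2}V_\mu\Theta v\|^2\le CM(k/\mu)\|v\|^2$. The sum over $\mu$ is at
most $CM\delta\|v\|^2$. On the other hand, Lemma \ref{lem:schur} and \eqref{eq:locL}
show that $\cS_{\rm III}(\Lambda^{-1})$ is a finite sum of operators
$\D\,O(\log k)\,\D'$. By \eqref{eq:off} it is $o(1)$ between two factors
$(1-\Theta)N^{-1}$. This proves \eqref{eq:cov1}.

For \eqref{eq:cov2} we may replace $G^*N^2G$ by $\Xi=\Lambda^{-2}N^2$. We have
$\Xi\le\Lambda^{-1}$, which takes care of band III. Also
$\Xi\lesssim\Lambda^{-3/2}+h^{3/2}$, so $[\Xi]_r\lesssim r$ for $r\ge h$. By
\eqref{eq:Smu}, the terms with $\mu<C_0k$ have total norm at most $CM$. Each of the
finitely many remaining terms of band II is $O(1)$. For these terms
$\Theta\cS_\mu(\Xi)\Theta=O(h^{1/2})$, by \eqref{eq:mis} and because
$\E V_\mu^2=O(h^{-1})$ and $\Xi(1-\Theta)=O(h^{3/2})$. So they are $o(1)$ in the norm
$\tn\cdot$.

For \eqref{eq:cov3} put $T=\Op(g)G$. By \eqref{eq:ploc} and Lemma \ref{lem:G},
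$[T]_r\le M^Cr$ for $r\ge h$. Hence $\|\cS_{\rm I}(T)\|\le M^C\delta^2$. Since
$\|[H,\Op(g)]\|\le CM$, interpolation gives $\|\Lambda^{1/2}T\Lambda^{1/2}\|\le M^C$.
By the Cauchy--Schwarz inequality and \eqref{eq:cov1},
$\tn{\cS_{\rm III}(T)}\le M^C\delta$.

In band II we apply Lemma \ref{lem:schur} with $r=h$, the Schwartz seminorm being at
most $C\delta^{-C}$. We then use \eqref{eq:ploc} and Lemma \ref{lem:return}. The sums
over cubes converge uniformly, because $[G]_h+[R_{\theta/h}]_h\le M^Ch$. We obtain
\[
  \limsup_{\theta\to0}\limsup_{h\to0}\,
  \|\cS_{\rm II}(\Op(g)(G-R_{\theta/h}))\|\le M^C\delta^{-C}\epsilon_* .
\]
Finally, $\cS_{\rm II}(\Op(g)R_{\theta/h})$ equals
\[
  \int\frac{\chi_{\rm II}(q)}{(h^2+|q|^2)^{(n+1)/2}}\,
  \sigma(aq\cdot q)\,e^{iq\cdot x/h}\Op(g)(P-i\theta)^{-1}e^{-iq\cdot x/h}\,
  (aq\cdot q)\sigma\,dq .
\]
For fixed $\theta$ this is a pseudodifferential operator. Its principal symbol is
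$m_g$ with $p-i\theta$ in place of $p-i0$, and it converges uniformly to $m_g$ as
$\theta\to0$.
\end{proof}

\subsection{Estimate of the free model}

\begin{proposition}\label{pro:free}
Under (A) or (B) one can fix $\delta$ so that
$\mathcal H=H+Z-iW+V_{\rm free}$ is invertible, with
\[
  \|\mathcal H^{-1}\|\le K,\qquad
  \|\Lambda^{1/2}\mathcal H^{-1}\Lambda^{1/2}\|=O(\log^2k),
\]
where $K$ does not depend on $h$.
\end{proposition}

\begin{proof}
We can make $\epsilon$ smaller than any prescribed power $M^{-C}$. Under (A) it is
enough to take $\delta$ small. Under (B) we take for $\delta$ a large negative power
of $M$, and then $\kappa$ large.

Identity \eqref{eq:transp} says that
$G^*\Op(b)G=\Im(\Op(e)G)+G^*O(h)G$. So Lemma \ref{lem:cov} gives
\[
  \cS(G^*\Op(b)G)\le\Op(\Im m_e)+\epsilon N^2 .
\]
Let $\theta_0=1/(2\sup_\Sigma b)$. By \eqref{eq:b},
$\Im m_e\le(1-\theta_0)b-\frac12$ on $\Sigma$. Choose $\tau=M^{-C}$ so small that
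$\tau\cS(G^*N^2G)\le\frac12(1+\delta N^2)$, and put $B=\Op(b)+\tau N^2$. By
\eqref{eq:gard} we have $\frac\tau2N^2\le B\le M^CN^2$, and
\[
  \cS(G^*BG)\le(1-\theta_0)\Op(b)+\epsilon N^2\le(1-\theta_0)B .
\]
By \eqref{eq:fock2}, $G\cc$ is thus a strict contraction for the norm defined by
$B$. Hence
\[
  \|N(1+G\cc)^{-1}N^{-1}\|\le M^C .
\]
By \eqref{eq:cov1}, $\|\Lambda^{1/2}G\cc N^{-1}\|=O(\log^{1/2}k)$. The identity
$(1+G\cc)^{-1}=1-G\cc(1+G\cc)^{-1}$ then gives
\[
  \|\Lambda^{1/2}(1+G\cc)^{-1}\Lambda^{-1/2}\|=O(\log^{1/2}k).
\]
By complex conjugation both bounds hold for $1+G^*\cc=(1+\cc^*G)^*$. So the left
side $\mathcal F$ of \eqref{eq:fock} is invertible, and
\[
  \|N\mathcal F^{-1}N\|\le M^C,\qquad
  \|\Lambda^{1/2}\mathcal F^{-1}\Lambda^{1/2}\|=O(\log k).
\]
Finally, $\mathcal H-\mathcal F=\Op(m)+Z-\cS(G)$. By \eqref{eq:cov3} and
\eqref{eq:gard}, $\tn{\mathcal H-\mathcal F}\le\epsilon$. A Neumann series concludes
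the proof.
\end{proof}

\subsection{Estimate of the freeness parameter}
Now $M$ and $\delta$ are fixed. Put $\bX=\Lambda^{-1/2}V\Lambda^{-1/2}$.

\begin{lemma}\label{lem:v}
If $\gamma=\gamma(n)$ is small, there is a deterministic orthogonal projection $\Pi'$
of rank at most $k^C$ such that $\bX'=\Pi'\bX\Pi'$ satisfies
\[
  \|\bX-\bX'\|_{\mathbb P}\le h^{1/4},\qquad
  \mathrm s(\bX')=O(\log^{1/2}k),\qquad\mathrm v(\bX')\le h^\gamma .
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection onto $\{\sqrt A\le k^{1+2\gamma}\}$. As in
\eqref{eq:mis}, $(1-\Pi)\bX\Theta=O(h^\infty)$. By \eqref{eq:off} and \eqref{eq:sup},
$\|(1-\Theta)\bX(1-\Theta)\|_{\mathbb P}\lessapprox h^{1/2}$. So we may replace $\bX$
by $\Pi\bX\Pi$. Summing the bound in (F2) over unit spectral intervals gives
\begin{equation}\label{eq:diag}
  \sup_x\,(\D\Pi\Lambda^{-1}\D)(x,x)\lesssim k^{n-1+C\gamma}.
\end{equation}
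Thus the operators $\one{B_{r_1}}\D\Lambda^{-1/2}\Pi$ have at most $k^C$ singular
values above $k^{-2}$. Let $\Pi'\le\Pi$ project onto the span of the corresponding
singular vectors. This gives the first claim. The second follows from
\eqref{eq:cov1}.

Write $V=\sum g_iV_i$ and let $\sum|t_i|^2\le1$. Then $\sum t_iV_i$ is a sum of
boundedly many operators $\D\,\tilde\sigma F\,\D'$. Here $\tilde\sigma\in C_c^\infty$
is fixed and, by Plancherel's theorem,
\[
  \|F\|_{L^2}\lesssim k^{(1-n)/2+C\gamma},\qquad
  \supp\hat F\subset\{|q|\gtrsim k^{1-\gamma}\}.
\]
We must bound their Hilbert--Schmidt norms between two factors $\Pi\Lambda^{-1/2}$.

Let $\gamma_1=\gamma_1(n)>0$ be small. Suppose that one of the two factors is
restricted to $|\sqrt A-k|\ge k^{\gamma_1}$. Together with its $\D$, that factor has
norm $O(k^{-\gamma_1/2})$. By \eqref{eq:diag}, the squared Hilbert--Schmidt norm is
then $O(k^{-\gamma_1+C\gamma})$.

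In the remaining block, band III is negligible by \eqref{eq:mis}, so that
$\D=\D'=1$. Take $\varphi\ge\one{[0,1]}$ as in (F2). The squared norm is at most the
sum of the integrals
\begin{equation}\label{eq:HS}
  \iint(\tilde\sigma F)(x)\,\overline{(\tilde\sigma F)(y)}\,
  \varphi_j(y,x)\varphi_{j'}(x,y)\,dx\,dy
\end{equation}
over the $O(k^{2\gamma_1})$ pairs of integers $j,j'=k+O(k^{\gamma_1})$.

Split \eqref{eq:HS} smoothly at $d(x,y)\simeq r:=k^{-4\gamma_1}$. By (F2) the product
of the kernels is $O(k^{n-1}d^{1-n})$. So Schur's test bounds the inner part by
$Ck^{n-1}r\|F\|^2$. The outer part has phases $\pm(j-j')d$ and $\pm(j+j')d$. Those of
the first kind give kernels which are smooth at scale $r$. They contribute
$O(h^\infty)$, because of the support of $\hat F$. For the second kind, recall that
$\partial_x\partial_yd$ has rank $n-1\ge1$. We apply H\"ormander's $L^2$ estimate
\cite[Theorem 2.1.1]{So} in one pair of variables, after a partition of unity, and
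get the bound $Ck^{n-1}k^{-1/2}r^{-C}\|F\|^2$.

Choose $\gamma_1$ so that $k^{-1/2}r^{-C}\le r$. Then the sum of the integrals
\eqref{eq:HS} is $O(k^{-2\gamma_1+C\gamma})$. Hence
$\mathrm v(\bX')^2\lesssim k^{-\gamma_1+C\gamma}$, and we take $\gamma\ll\gamma_1$.
\end{proof}

\subsection{Conclusion of the proof}

\subsubsection{Proof of Theorem \ref{the:1}}
Let $T_0=\Lambda^{-1/2}(H+Z-iW)\Lambda^{-1/2}$, which has norm $O(1)$. For a
selfadjoint $U$ and $0\le t\le1/(2K)$ put
\[
  \mathbf T_t(U)=\begin{pmatrix}t\Lambda^{-1}&T_0+U\\T_0^*+U&t\Lambda^{-1}\end{pmatrix}.
\]
By Proposition \ref{pro:free}, the inverse of $\mathbf T_0(\bX_{\rm free})$ has norm
$O(\log^2k)$, and it has norm at most $K$ between two factors $\Lambda^{-1/2}$. A
Neumann series in $t$ gives $\|\mathbf T_t(\bX_{\rm free})^{-1}\|=O(\log^4k)$. The
same holds for $\bX'_{\rm free}$, because
$\|\bX_{\rm free}-\bX'_{\rm free}\|\le2h^{1/4}$.

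To reduce to finite dimension, approximate $\mathbf T_t(0)$ within $h$ by a
selfadjoint operator $A_0$ with $O(k)$ distinct eigenvalues. The smallest
$A_0$-invariant subspace containing the range of $\Pi'\oplus\Pi'$ has dimension at
most $k^C$. On its orthogonal complement both the Gaussian and the free perturbation
vanish. On the subspace itself we apply (G2), with deviation parameter $\log k$,
and Lemma \ref{lem:v}. We do this for $t$ in a net of mesh $h$. It follows that, with
overwhelming probability,
\[
  \|\mathbf T_t(\bX')^{-1}\|=O(\log^4k)\qquad\text{for all }0\le t\le1/(2K).
\]

The errors in Lemma \ref{lem:v} and Proposition \ref{pro:red} are positive powers of
$h$. So $\mathbf T_t(U)$ is also invertible for all these $t$ when
$U=\bX+\Lambda^{-1/2}\mathcal E\Lambda^{-1/2}$. Taking $t=0$, we see that
$\mathcal G=(H+Z-iW+V+\mathcal E)^{-1}$ exists. Moreover
\[
  1+t\begin{pmatrix}0&\mathcal G^*\\\mathcal G&0\end{pmatrix}
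  \quad\text{is invertible for }0\le t\le1/(2K).
\]
The block matrix is selfadjoint and has $-\|\mathcal G\|$ in its spectrum. Hence
$\|\mathcal G\|\le2K$.

In Proposition \ref{pro:liou} we have $\rho|u|^2=e^{2\phi_>}|v|^2$, and $\phi_>$ is
small. So \eqref{eq:cap} holds in $L^2(\rho\,dx)$, with constant $3K$, with
overwhelming probability. This event depends only on $\zeta$. By the Borel--Cantelli
lemma, almost surely it occurs for all large $k$ with $k^2\in\mathbb N$. Lemma
\ref{lem:glue} completes the proof.\qed

\subsubsection{Proof of Theorem \ref{the:2}}\label{sub:thm2}
Estimate \eqref{eq:sup} and Lemma \ref{lem:nck} hold for every $\nu$. We use them with
the exponent $\nu'=\min(\nu,3/4)$ and with $\delta=1$. They give
$\|\bX\|_{\mathbb P}\lessapprox h^{\nu'-1/2}$ and $Z=O(h^{2\nu'-1})$, and Proposition
\ref{pro:red} remains valid. So almost surely, along $k^2\in\mathbb N$, the form
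\eqref{eq:liou} is that of $H-iW+\mathcal E'$ with
$\|\Lambda^{-1/2}\mathcal E'\Lambda^{-1/2}\|\to0$.

The inverses of $H-i$ and $H-i+\mathcal E'$ have the form
$\Lambda^{-1/2}O(1)\Lambda^{-1/2}$. Suppose that one of $H-iW$ and
$H-iW+\mathcal E'$ has a uniformly bounded inverse on $L^2$. By the resolvent
identity this inverse has the same form. By a Neumann series, so does the inverse
of the other operator. By Lemma \ref{lem:glue}, \eqref{eq:main} therefore holds at
high frequency for $L$ if and only if it holds for $A$.

If no ray is trapped, it holds for $A$ by Lemma \ref{lem:G} with $\sigma=0$.
Conversely, if it holds for $A$, the argument of Section \ref{sec:cor} gives
\[
  \int_\R\|\one{B_{r_0+1}}e^{-itH}\Theta f\|^2dt\le C\|f\|^2
\]
uniformly for small $h$. By Egorov's theorem this fails for coherent states centered
on a trapped ray.\qed

\section{Proof of the Corollaries}\label{sec:cor}

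For $s>1/2$ we have $\|\bra x^{-s}v\|\lesssim\|v\|_Y$ and
$\|f\|_{Y^*}\lesssim\|\bra x^sf\|$. So \eqref{eq:main} and Stone's formula give
\[
  \|\bra x^{-s}\one I(L)\|^2=\|\bra x^{-s}\one I(L)\bra x^{-s}\|\lesssim E^{-1/2}|I|
\]
on $L^2(\rho\,dx)$, for every interval $I\subset[E,2E]$ with $E\ge k_0^2$. This
proves absolute continuity. Splitting an arbitrary interval $I$ into dyadic pieces,
we also get
\[
  \|\bra x^{-s}L^{1/4}\Pi_0\one I(L)\|^2\lesssim|I|,\qquad
  \|\bra x^{-s}\Pi_0\one I(\sqrt L)\|^2\lesssim|I| .
\]
By Kato's criterion (\cite{Ka}, \cite[Theorem XIII.25]{RS}), these inequalities are
equivalent to the global estimates of Corollaries \ref{cor:1} and \ref{cor:2}. Since
$L^{1/4}(1-\Pi_0)$ is bounded, $\Pi_0$ can be dropped on bounded time
intervals.\qed

\end{document}
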